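# The jeu de taquin forest converges to the Brownian web

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the joint scaling limit of all jeu de taquin paths of the Plancherel-random infinite Young tableau. Near any bulk direction, the forest of sliding paths and the tree that encodes the preimages of the tableau converge to the Brownian web and its dual. We deduce the two main conjectures of Marciniak and Śniady: the sliding path has Brownian fluctuations, and the box created by Schensted insertion has Gaussian fluctuations. We also show that the first $n$ boxes meet $(1.868\ldots+o(1))\,n^{1/4}$ trees of the forest. The proofs rest on two exact martingales and a rigidity theorem for Kerov's transition measure.

## 1. Introduction

Let $w_1,w_2,\dots$ be independent uniform variables in $[0,1]$. Their RSK recording tableau $T=Q(w_1,w_2,\dots)$ is the *Plancherel-random infinite tableau*. Let $\lambda^n$ be the diagram formed by its entries $1,\dots,n$, and let $P_n$ be the insertion tableau of $w_1,\dots,w_n$.

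Joining each box of $T$ to the smaller of its right and lower neighbours gives the *jeu de taquin forest*. The path from the corner box is the sliding path of the map $\operatorname{jdt}$. Joining each box instead to the larger of its left and upper neighbours gives a tree. The infinite branches of this tree are the sliding paths of the tableaux in $\operatorname{jdt}^{-1}(T)$.

Let $F$ be the distribution function of the semicircle density $f(u)=\frac1{2\pi}\sqrt{4-u^2}$. Let
$$\Omega(u)=\tfrac2\pi\Big(u\arcsin\tfrac u2+\sqrt{4-u^2}\Big)\qquad(|u|\le2)$$
be the Logan–Shepp–Vershik–Kerov curve, extended by $|u|$ outside $[-2,2]$. The box in row $i$ and column $j$ has *content* $j-i$ and *Russian coordinates* $(j-i,\,j+i)$.

### Previous results

* Romik and Śniady [RS1] proved that the sliding path is asymptotically straight and that its direction determines $w_1$.
* In [RS2] they introduced the forest and proved that the directions of its trees are in bijection with the letters $w_i$. That paper also contains simulations and conjectures. Our claims of novelty concern proofs, not predictions.
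* Marciniak and Śniady [MS1, MS2] proved Gaussian fluctuations for insertion into a random tableau, under hypotheses on the transition measure of its shape. The Plancherel case is left open as the first main conjecture of [MS1]. Their second main conjecture is a Donsker theorem for the sliding path.
* Herden et al. [H] determined $\operatorname{jdt}^{-1}(T)$ for tableaux with finitely many rows, and asked about preimages in the full quadrant.

### New results

We identify the addable and removable boxes of a diagram with their contents.

A *forward path* $(y_m)_{m\ge n}$ starts at a removable box of $\lambda^n$. If the entry $m+1$ has content $y_m\pm1$, then $y_{m+1}$ is that content. Otherwise $y_{m+1}=y_m$. These are the paths of the forest, and $y_m$ is always removable in $\lambda^m$.

A *backward path* $(x_m)_{m\le n}$ starts at an addable box of $\lambda^n$. If the entry $m$ has content $x_m\pm1$, then $x_{m-1}$ is that content. Otherwise $x_{m-1}=x_m$. We also allow infinite sequences $(x_m)_{m\ge0}$ of addable boxes obeying this rule. They correspond bijectively to the preimages $U$ of $T$, through $\lambda^{m+1}(U)=\lambda^m+x_m$.

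The *direction* of an infinite path $(u_n)$ of either kind is $\lim F(u_n/\sqrt n)$. Put
$$v(z)=\frac{(4-F^{-1}(z)^2)^{3/2}}{12\pi},\qquad 0\le z\le 1 .$$
Fix $z\in(0,1)$. For $c>0$, rescale content and time by
$$(u,n)\longmapsto\Big(c^{1/4}\,\frac{F(u/\sqrt n)-z}{\sqrt{v(z)}},\ -\sqrt{c/n}\Big),\tag{1.1}$$
and interpolate linearly. Time $0$ corresponds to $n=\infty$. Let $\mathcal W^c$ and $\widehat{\mathcal W}^c$ be the closures of the sets of all rescaled forward and backward paths.

**Theorem 1.** *As $c\to\infty$, the pair $(\mathcal W^c,\widehat{\mathcal W}^c)$ converges in distribution to the standard Brownian web and its dual, on every time interval $[-L,0]$.*

The topology is the usual Hausdorff topology on sets of paths, recalled in Section 7.

**Theorem 2 (the Marciniak–Śniady conjectures).** *Fix $z\in(0,1)$, and put $u_0=F^{-1}(z)$ and $\sigma^2=\frac\pi3\sqrt{4-u_0^2}$.*

(a) *Let $\mathbf j_n$ be the Russian coordinates of the last box with entry at most $n$ on the sliding path of $Q(1-z,w_1,w_2,\dots)$. Then, locally uniformly in $t\ge0$,*
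$$c^{-1/4}\Big(\mathbf j_{\lfloor ct^2\rfloor+1}-t\sqrt c\,\big(u_0,\Omega(u_0)\big)\Big)\ \Longrightarrow\ \sigma B_t\cdot\big(1,\Omega'(u_0)\big),$$
*where $B$ is a standard Brownian motion.*

(b) *Let $\mathbf i_n$ be the Russian coordinates of the box created by row-inserting $z$ into $P_n$. Then*
$$n^{-1/4}\big(\mathbf i_n-\sqrt n\,(u_0,\Omega(u_0))\big)\Longrightarrow\sigma B_1\cdot(1,\Omega'(u_0)).$$

**Theorem 3.** *The number $\mathcal N_n$ of trees of the forest that meet $\lambda^n$ satisfies*
$$\frac{\mathcal N_n}{n^{1/4}}\longrightarrow\frac{\sqrt3}{\pi}\int_{-2}^2\frac{du}{(4-u^2)^{1/4}}=1.868\ldots\qquad\text{in }L^1 .$$
*The same holds for the number of different boxes that can be created by row-inserting a number into $P_n$.*

Let $F_\lambda$ be the distribution function of Kerov's transition measure of $\lambda$, and let $\omega_\lambda$ be the profile of $\lambda$ in Russian coordinates.

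**Theorem 4.** *For all $\epsilon,A>0$, with probability $1-O(n^{-A})$,*
$$\sup_{u\in\mathbb R}\big|F_{\lambda^n}(u)-F(u/\sqrt n)\big|\le n^{-1/2+\epsilon},\qquad \sup_{|u|\le2\sqrt n}\big|\omega_{\lambda^n}(u)-\sqrt n\,\Omega(u/\sqrt n)\big|\le n^{\epsilon}.$$

The exponent $-1/2$ is optimal, because the transition measure lives on $\mathbb Z$. The bound on the profile is included for completeness and is not claimed as new.

The main idea is that the transition mass $K$ to the left of a forward path is an exact martingale, and so is $K^2+V$ for an explicit quantity $V$. The quadratic variation of $K$ depends on the microscopic surroundings of the path. To leading order, $V$ depends only on the macroscopic shape. The second martingale therefore replaces an ergodic theorem for the environment seen from the path.

## 2. Preliminaries

For an addable box $x$ and a removable box $y$ of $\lambda$, put
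$$p_\lambda(x)=\frac{\dim(\lambda+x)}{(|\lambda|+1)\dim\lambda},\qquad q_\lambda(y)=\frac{|\lambda|\dim(\lambda-y)}{\dim\lambda}.$$
The sequence $(\lambda^n)$ is a Markov chain with transition measure $p_\lambda$. We write $(\mathcal F_n)$ for its filtration. Addable and removable contents strictly interlace. Kerov's formulas [K] are
$$G_\lambda(\zeta):=\frac{\prod_y(\zeta-y)}{\prod_x(\zeta-x)}=\sum_x\frac{p_\lambda(x)}{\zeta-x},\qquad \frac1{G_\lambda(\zeta)}=\zeta-\sum_y\frac{q_\lambda(y)}{\zeta-y},\tag{2.1}$$
$$G_{\lambda+x}(\zeta)=r(\zeta-x)\,G_\lambda(\zeta),\qquad r(d)=\frac{d^2}{d^2-1},\tag{2.2}$$
$$\log\big(\zeta G_\lambda(\zeta)\big)=\frac12\int\frac{\omega_\lambda(a)-|a|}{(\zeta-a)^2}\,da.\tag{2.3}$$
Formula (2.3) also relates $\Omega$ to the Cauchy transform of the semicircle law.

**No two paths cross.** Two paths of the same kind move by at most one per step, and they are at distance at least two until they merge.

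Suppose a forward and a backward path crossed when the box $x$ is added to $\lambda$. Both would have to move. One of $x\pm1$ would then be removable in $\lambda$ and addable in $\lambda+x$, which (2.2) excludes.

We use the following known facts.

* **(R1)** Deleting the first letter of a word applies $\operatorname{jdt}$ to its recording tableau. Reversing a word and replacing each letter $w$ by $1-w$ preserves its RSK shape [Sa].
* **(R2)** For fixed $z$, the content of the box created by inserting $z$ into $P_n$, divided by $\sqrt n$, tends to $F^{-1}(z)$ in probability [RS1, Theorem 5.1].
* **(R3)** Almost surely, the forward paths in each tree have a common direction. This defines a bijection from the trees to $\{1-w_1,1-w_2,\dots\}$ [RS2]. (The direction used there is one minus ours.)

Forward directions are thus dense in $[0,1]$. Since paths do not cross, every infinite backward path also has a direction. Define the box
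$$x_n(z)=\operatorname{sh}(1-z,w_1,\dots,w_n)/\lambda^n .$$
From (R1) and (R2) we obtain:

* **(R4)** For fixed $n$, the function $z\mapsto x_n(z)$ has the same law as the function sending $z$ to the box created by inserting $z$ into $P_n$. For fixed $z$, the sequence $(x_n(z))$ is an infinite backward path, almost surely of direction $z$. The Russian coordinates of $x_n(z)$ are $\mathbf j_{n+1}$.

## 3. Rigidity: proof of Theorem 4

Let $\lambda$ have the Poissonized Plancherel law
$$\mathbb P(\lambda)=e^{-N^2}N^{2|\lambda|}(\dim\lambda/|\lambda|!)^2,$$
with $N$ large. Fix an integer $k\ge1$, on which constants may depend. For $\zeta=u+i\eta$ with $|u|\le2N$ and $\eta>0$, put
$$\theta=\zeta/N,\qquad m=NG_\lambda(\zeta),\qquad \xi=m+m^{-1}-\theta,\qquad D=m^{-1}-m.$$
Let $D_0=\sqrt{\theta^2-4}$ with $\operatorname{Im}D_0>0$. Then $m_0=(\theta-D_0)/2$ is the Cauchy transform of the semicircle law at $\theta$. We have
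$$D^2-D_0^2=2\theta\xi+\xi^2,\qquad \operatorname{Im}D\ge|\operatorname{Im}m|,\qquad \operatorname{Im}D_0\ge|D_0|/\sqrt2.\tag{3.1}$$
The last inequality holds because $\operatorname{Re}(\theta^2-4)<0$.

**Step 1: a loop equation.** By (2.1),
$$\xi=\frac1N\sum_x\frac{N^2p_\lambda(x)-q_\lambda(x)}{\zeta-x}.$$
In particular, $\xi$ has moments of all orders. Also $N^2\,\mathbb P(\lambda)p_\lambda(x)=\mathbb P(\lambda+x)q_{\lambda+x}(x)$. Writing $\nabla_x\Phi=\Phi(\lambda+x)-\Phi(\lambda)$, we get
$$\mathbb E[\xi\Phi]=-N\,\mathbb E\sum_x\frac{p_\lambda(x)\nabla_x\Phi}{\zeta-x}.\tag{3.2}$$
The case $\Phi=1$ is Nekrasov's equation [N]. Our use of high moments is modelled on the method of [BMP] for $\beta$-ensembles.

Assume $\eta\ge2$, and put $Y=(|D|+\eta^{-2})/\eta$. By (2.2) and the inequality $|m|\le|D|+1$,
$$|\nabla_x\xi|=\frac1{|\zeta-x|^2}\Big|-D+\frac m{(\zeta-x)^2-1}\Big|\le\frac{2\eta Y}{|\zeta-x|^2}\le Y .$$
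Moreover, $N\sum_xp_\lambda(x)|\zeta-x|^{-3}\le|\operatorname{Im}m|/\eta^2\le Y/\eta$. Taking $\Phi=\xi^{k-1}\bar\xi^k$ in (3.2) gives
$$\mathbb E|\xi|^{2k}\le4k\,\mathbb E\big[Y^2(|\xi|+Y)^{2k-2}\big].$$
Hölder's inequality yields $\|\xi\|_{2k}\le C\|Y\|_{2k}$. By (3.1), $|D|\le|D_0|+\sqrt{2|\theta\xi|}+|\xi|$. For $\eta$ above a constant $\eta_0$, the terms containing $\xi$ can be absorbed, and
$$\|\xi\|_{2k}\le C\Big(\frac{|D_0|}\eta+\frac{1+|\theta|}{\eta^2}\Big).\tag{3.3}$$

**Step 2: a local law.** We claim that
$$\|m-m_0\|_k\le C\min(1/\eta,\ N/\eta^2)\qquad(\eta\ge\eta_0).\tag{3.4}$$

Suppose $\eta\le N$, and put $X=|D^2-D_0^2|$. By (3.3), $\|X\|_k\le C(|D_0|/\eta+\eta^{-2})$. By (3.1), $|D+D_0|\ge|D_0|/\sqrt2$, and hence $|D-D_0|\le4|D+D_0|$. Therefore
$$|D-D_0|\le\min\big(\sqrt2X/|D_0|,\ 2\sqrt X\big).$$
Use the first bound if $|D_0|\ge1/\eta$ and the second otherwise. This gives $\|D-D_0\|_k\le C/\eta$. Now (3.4) follows from $2(m-m_0)=\xi-(D-D_0)$.

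If $\eta\ge N$, use the identity $(m-m_0)(m-m_0^{-1})=m\xi$. Here $|m|\le N/\eta$, $|m-m_0^{-1}|\ge\eta/N$ and $\|\xi\|_k\le C/N$. This proves (3.4).

**Step 3: the distribution function.** For $u\in\mathbb Z+\frac12$,
$$F_\lambda(u)-F(u/N)=\frac1{\pi N}\int_0^\infty\operatorname{Re}(m-m_0)\,d\eta .$$
All atoms are at distance at least $\frac12$ from $u$. So for $\eta\le\eta_0$,
$$|G_\lambda(u+i\eta)-G_\lambda(u+i\eta_0)|\le C|\operatorname{Im}G_\lambda(u+i\eta_0)|.$$
Together with (3.4) and $|m_0|\le 1$, this gives $\|F_\lambda(u)-F(u/N)\|_k\le CN^{-1}\log N$.

**Step 4: the profile.** Put $\psi=\omega_\lambda-N\Omega(\cdot/N)$, and let $H(\eta)$ be its Poisson integral at $u+i\eta$. By (2.3), $H'(\eta)=\frac2\pi\log|m/m_0|$. Thus
$$|H'(\eta)|\le|m-m_0|\,\big(|m|^{-1}+|m_0|^{-1}\big).$$
Apply (3.3) and (3.4) with $2k$ in place of $k$, enlarging $\eta_0$. The last factor has $L^{2k}$ norm at most $C(1+\eta/N)$, so $\|H'(\eta)\|_k\le C/\eta$.

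The function $\psi$ is $2$-Lipschitz and $\int|\psi|\le2(|\lambda|+N^2)$. Hence
$$|H(N^2)|\le1+|\lambda|/N^2,\qquad |\psi(u)-H(\eta_0)|\le C\log(N+|\lambda|).$$
Integrating $H'$ over $[\eta_0,N^2]$ gives $\|\psi(u)\|_k\le C\log N$.

Finally, take $N^2=n$ and condition on $|\lambda|=n$, an event of probability at least $C^{-1}n^{-1/2}$. Apply Markov's inequality with $k$ large at the half-integers of $[-2N,2N]$. Monotonicity and Lipschitz continuity give the bounds at the remaining points. ∎

## 4. Two exact martingales

Let $y$ be removable in $\lambda$, and write $p=p_\lambda$. Let $A$ and $B$ be the sets of addable contents below and above $y$. Define
$$K(\lambda,y)=\sum_{a\in A}p(a),\qquad V(\lambda,y)=\sum_{a\in A,\,b\in B}\frac{p(a)p(b)}{b-a+1}.$$
These expressions appear in [MS2] as the mean and variance of an insertion threshold. We study their evolution along a forward path.

Suppose that $x\in B$ is added. By (2.2), the set $A$ is unchanged, even if the path moves, and each $p(a)$ is multiplied by $r(x-a)$. The case $x\in A$ is symmetric. So $K$ changes by
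$$\Delta_x=\sum_{a\in A}\frac{p(a)}{(x-a)^2-1}\quad(x\in B),\qquad \Delta_x=-\sum_{b\in B}\frac{p(b)}{(b-x)^2-1}\quad(x\in A).\tag{4.1}$$
Put $\Gamma=\sum_xp(x)\Delta_x^2$. Write $K_n,V_n,\Gamma_n$ for the values of these quantities along a forward path.

**Proposition 5.** *We have $\mathbb E[K_{n+1}\mid\mathcal F_n]=K_n$ and $\mathbb E[V_{n+1}\mid\mathcal F_n]=V_n-\Gamma_n$. Thus $K_n$ and $K_n^2+V_n$ are martingales.*

*Proof.* The first identity is immediate from (4.1).

For the second, add a box $x\in B$, and mark the new quantities with primes. Taking residues in (2.2) gives, for any function $\phi$,
$$\sum_{b\in B'}p'(b)\phi(b)=\sum_{b\in B}p(b)r(b-x)\phi(b)+\tfrac12G_\lambda(x+1)\phi(x+1)-\tfrac12G_\lambda(x-1)\phi(x-1).$$
This includes the case $x-1=y$, because $G_\lambda(y)=0$.

Take $\phi(b)=1/(b-a+1)$ with $a\in A$, put $d=x-a$, and expand $G_\lambda(x\pm1)$ by (2.1). For $b\in B$, the coefficient of $p(b)$ is $\phi(b)$ plus the second divided difference of $\phi$ at $b,x-1,x+1$. It therefore equals
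$$\phi(b)\Big(1+\frac1{d(d+2)}\Big).$$
For $\tilde a\in A$ and $e=x-\tilde a$, the coefficient of $p(\tilde a)$ is
$$\frac1{2(d+2)(e+1)}-\frac1{2d(e-1)}=-\frac{d+e+1}{d(d+2)(e^2-1)}.$$
Multiplying by $p'(a)=p(a)r(d)$ and summing over $a$ gives
$$V'-V=\sum_{a\in A,\,b\in B}p(a)p(b)\,S_1(b-a,x-a)+\sum_{a,\tilde a\in A}p(a)p(\tilde a)\,S_2(x-a,x-\tilde a),$$
where
$$S_1(d,e)=\frac2{(d+1)(e-1)(e+2)},\qquad S_2(d,e)=-\frac{d(d+e+1)}{(d+2)(d^2-1)(e^2-1)}.$$
The mirror image of this formula holds for $x\in A$.

Average over $x$, and collect the terms with one index $a\in A$ and two indices $b,\tilde b\in B$. With $d=b-a$ and $e=\tilde b-a$, they equal
$$\sum_{a,b,\tilde b}p(a)p(b)p(\tilde b)\big(S_1(e,d)+S_2(d,e)\big)=\sum_{a,b,\tilde b}p(a)p(b)p(\tilde b)\,\frac{e-d-1}{(d^2-1)(e^2-1)} .$$
The part containing $e-d$ cancels by symmetry, leaving $-\sum_{a\in A}p(a)\Delta_a^2$. The terms with two indices in $A$ likewise give $-\sum_{b\in B}p(b)\Delta_b^2$. ∎

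Put $\rho_n=n^{-0.49}$. Call a diagram $\lambda$ with $n$ boxes *good* if $\sup_u|F_\lambda(u)-F(u/\sqrt n)|\le\rho_n$. Let
$$\beta_n=\mathbb P(\lambda^m\text{ is not good for some }m\ge n\mid\mathcal F_n).$$
By Theorem 4, $\mathbb E\beta_n$ decays faster than any power of $n$. In a good diagram,
$$p(x)\le2\rho_n,\qquad|\Delta_x|\le\frac{2\rho_n}{|x-y|},\qquad|K-F(y/\sqrt n)|\le\rho_n.\tag{4.2}$$
In particular, $K_\infty=\lim K_n$ is the direction of the path.

**Lemma 6.** *In a good diagram with $n$ boxes, $V=v(K)n^{-1/2}+O(\rho_n^2)$. The function $v$ is concave and $1$-Lipschitz.*

*Proof.* Let $\nu$ be the measure with distribution function $F(\cdot/\sqrt n)$. For a positive monotone function $\phi$ on a half-line, the integrals of $\phi$ against $p$ and $\nu$ differ by at most $2\rho_n\sup\phi$. In particular, both measures integrate $1/(|x-y|+1)$ to $O(\rho_n)$.

Replacing $p$ by $\nu$ in $V$, one variable at a time, therefore costs $O(\rho_n^2)$. Replacing $b-a+1$ by $b-a$ then costs $O(n^{-1}\log n)$. So
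$$V=n^{-1/2}\mathcal E(y/\sqrt n)+O(\rho_n^2),\qquad\mathcal E(u)=\iint_{a<u<b}\frac{f(a)f(b)}{b-a}\,da\,db.$$
Regularize the kernel to $(b-a)/((b-a)^2+\delta^2)$ and let $\delta\to0$. This shows that
$$\mathcal E'(u)=f(u)\ \mathrm{p.v.}\!\int\frac{f(b)\,db}{b-u}=-\frac{uf(u)}2 .$$
Hence $\mathcal E=v\circ F$ and $v'=-F^{-1}/2$. The lemma follows from (4.2). ∎

Proposition 5 and Lemma 6 give, for any $\mathcal F_n$-measurable starting box,
$$\mathbb E[(K_\infty-K_n)^2\mid\mathcal F_n]\le V_n\le Cn^{-1/2}+\beta_n.\tag{4.3}$$
They also give, for $n\le n'\le\infty$,
$$\mathbb E\Big[\sum_{n\le m<n'}\Gamma_m\,\Big|\,\mathcal F_n\Big]=v(K_n)\big(n^{-1/2}-n'^{-1/2}\big)+O(n^{-3/4}+\beta_n).\tag{4.4}$$
Indeed, for finite $n'$ the left side is $V_n-\mathbb E[V_{n'}\mid\mathcal F_n]$, and (4.3) controls $v(K_{n'})-v(K_n)$.

Now take two removable boxes $y<y'$. From here on, primes refer to the second box. Put
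$$g=K'-K>0,\qquad\Gamma^\times=\sum_xp(x)\Delta_x\Delta'_x.$$
In a good diagram, (4.2) gives $y'-y\ge g/(2\rho_n)$ and
$$|\Gamma^\times|\le8\rho_n^3\sum_{x\ne y,y'}\frac1{|x-y||x-y'|}\le\frac{C\rho_n^3}{\sqrt{y'-y}}.$$
Therefore
$$|\Gamma^\times|\le Cn^{-1.47}\ \text{ for all }g,\qquad|\Gamma^\times|\le Cn^{-1.52}\ \text{ if }g\ge n^{-3/8}.\tag{4.5}$$

## 5. Finitely many paths

Let $y(a,n)$ be the removable box of $\lambda^n$ whose value of $K$ is closest to $a$, with ties broken to the left. If $\lambda^n$ is good and $a\in[0,1]$, this value is within $2\rho_n$ of $a$. Put $n(s)=\lfloor c/s^2\rfloor$ for $s<0$, and $n(0)=\infty$.

Fix finitely many triples $(z_i,a_i,s_i)\in(0,1)\times\mathbb R\times(-\infty,0)$. Start the $i$th forward path at time $n_i=n(s_i)$ from the box $y(z_i+c^{-1/4}\sqrt{v(z_i)}\,a_i,\ n_i)$. Put
$$X_i^c(s)=c^{1/4}v(z_i)^{-1/2}\big(K^i_{n(s)}-z_i\big),\qquad s_i\le s\le0 .$$

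**Proposition 7.** *The processes $X_i^c$ converge jointly in distribution, in the uniform norm, to standard Brownian motions $X_i$ started at $(a_i,s_i)$. Those with the same $z_i$ are coalescing Brownian motions. Groups with different $z_i$ are independent.*

*Proof.* Each $X_i^c$ is a martingale, and $X_i^c(s_i)\to a_i$ in $L^2$. Its predictable bracket is
$$A_i^c(s)=\frac{\sqrt c}{v(z_i)}\sum_{n_i\le m<n(s)}\Gamma^i_m .$$
Let $\alpha=A_i^c(s')-A_i^c(s)$, where $s_i\le s<s'\le0$. By (4.3) and (4.4), $\mathbb E[\alpha\mid\mathcal F_{n(s)}]\to s'-s$ in $L^1$. Expanding the square and applying (4.4) to the inner sum gives
$$\mathbb E\alpha^2\le\frac{2c}{v(z_i)^2}\,\mathbb E\sum_{n(s)\le m<n(s')}\Gamma_m^i\,\mathbb E\Big[\sum_{m\le l<n(s')}\Gamma_l^i\,\Big|\,\mathcal F_m\Big]\le C(s'-s)^2+o(1).$$
The errors $\beta_m$ are negligible because $\Gamma^i_m\le1$.

Divide $[s_i,s]$ into $k$ equal parts. The conditionally centred increments of $A_i^c$ are orthogonal, so their sum has second moment at most $C/k+o(1)$. Letting $k\to\infty$ shows that $A_i^c(s)\to s-s_i$ in $L^1$.

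By (4.2), the largest squared jump of $X_i^c$ and the largest jump of $A_i^c$ both have expectation $O(\sqrt c\,(\rho_{n_i}^2+\mathbb E\beta_{n_i}))=o(1)$. The martingale central limit theorem [EK, Theorem 7.1.4] shows that each $X_i^c$ converges to Brownian motion. Second moments converge too, so the squares $X_i^c(s)^2$ are uniformly integrable.

The increments of the mixed brackets $\langle X_i^c,X_j^c\rangle$ are dominated by those of $A_i^c+A_j^c$. Take a joint subsequential limit of all the processes and brackets. By uniform integrability, the $X_i$ are martingales in the joint filtration, and their brackets are the limits of the discrete ones.

By (4.5), the steps at which the diagram is good and the gap is at least $m^{-3/8}$ contribute at most
$$C\sqrt c\sum_{m\ge n_i}m^{-1.52}=o(1)$$
to the total variation of a mixed bracket. Hence $\langle X_i,X_j\rangle=0$ if $z_i\ne z_j$. If $z_i=z_j$, the bracket is constant on every interval on which $X_i\ne X_j$.

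If $z_i=z_j$, then $|X_i^c-X_j^c|$ is a martingale once both paths have started, because they do not cross. So $|X_i-X_j|$ is a nonnegative martingale, and it is absorbed at $0$. Lévy's characterization, applied between successive starting and meeting times, identifies the limit. ∎

## 6. Exact coalescence

Proposition 7 leaves open the possibility that two discrete paths stay close without merging. The next estimate rules this out, even for adjacent removable boxes.

**Proposition 8.** *Fix a compact interval $J\subset(0,1)$ and $h>0$. There is a constant $C$ such that the following holds for large $n$. If $\lambda^n$ is good and $y<y'$ are removable boxes with $K,K'\in J$, then*
$$\mathbb P\big(\text{their paths have not merged by time }\lceil(1+h)n\rceil\ \big|\ \mathcal F_n\big)\le C\big(n^{1/4}g_n+\sqrt n\,\beta_n\big).$$

*Proof.* All expectations are conditional on $\mathcal F_n$. We may assume $g_n<n^{-1/4}$. Let $J'\subset(0,1)$ be a compact interval containing $J$ in its interior. Let $\tau$ be the first time $m\ge n$ at which one of the following occurs:
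$$m=\lceil(1+h)n\rceil,\qquad g_m=0,\qquad g_m\ge n^{-1/4},\qquad K_m\notin J',\qquad\lambda^m\text{ is not good}.$$

By (4.1), adding $x$ changes the martingale $g$ by
$$\sum_{a\in(y,y')}\frac{p(a)}{(x-a)^2-1}\ \text{ if }x\notin(y,y'),\qquad-\sum_{a\notin(y,y')}\frac{p(a)}{(x-a)^2-1}\ \text{ if }x\in(y,y').\tag{6.1}$$
In particular, $g_{m+1}\le\frac43g_m$. Let $\Gamma^g=\Gamma+\Gamma'-2\Gamma^\times$ be the conditional variance of this increment.

*Step 1: a lower bound on $\Gamma^g$.* Let $n\le m<\tau$, and put $\ell=C_0m^{0.01}$. If $C_0=C_0(J')$ is large, goodness implies that both $(y_m-\ell,y_m)$ and $(y_m,y_m+\ell)$ have $p$-mass at least $\rho_m$.

The addable boxes in $(y_m,\min(y'_m,y_m+\ell))$ thus have total mass at least $\min(g_m,\rho_m)>0$. By (6.1), adding any of them decreases $g$ by at least $\rho_m/(2\ell)^2\ge C^{-1}n^{-0.51}$. Since $g$ cannot become negative,
$$g_m\ge C^{-1}n^{-0.51},\qquad\Gamma^g_m\ge C^{-1}n^{-1.53}.\tag{6.2}$$

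*Step 2: an upper bound on $\sum\Gamma_m$.* Put $\gamma=n^{-3/8}$. By (4.5) and (6.2), for $m<\tau$,
$$\Gamma_m\le\Gamma_m^g+2|\Gamma_m^\times|\le\Gamma^g_m+Cn^{0.06}\,\Gamma^g_m\mathbf 1_{g_m\le\gamma}+Cn^{-1.52}.$$
Optional stopping gives $\mathbb E\sum_{n\le m<\tau}\Gamma_m^g\le\mathbb Eg_\tau^2\le\frac43n^{-1/4}g_n$.

For the second term, let $\phi(g)=g(4\gamma-g)$ for $g\le2\gamma$, and $\phi(g)=4\gamma^2$ otherwise. This function is concave and nonnegative on $[0,\infty)$. The supermartingale $\phi(g_m)$ has drift exactly $-\Gamma^g_m$ when $g_m\le\gamma$. So $\mathbb E\sum_m\Gamma_m^g\mathbf 1_{g_m\le\gamma}\le4\gamma g_n$. Altogether,
$$\mathbb E\sum_{n\le m<\tau}\Gamma_m\le Cn^{-1/4}g_n+Cn^{-1.52}\,\mathbb E(\tau-n).\tag{6.3}$$

*Step 3: a lower bound on $\sum\Gamma_m$.* Concavity gives $v(K_n)\ge\mathbb Ev(K_\tau)$. By (4.2), $K_\tau$ is within $2\rho_n$ of $J'$. Proposition 5 and Lemma 6 therefore give
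$$\begin{aligned}\mathbb E\sum_{n\le m<\tau}\Gamma_m=V_n-\mathbb EV_\tau&\ge\mathbb E\big[v(K_\tau)(n^{-1/2}-\tau^{-1/2})\big]-C\rho_n^2-\beta_n\\&\ge C^{-1}n^{-3/2}\,\mathbb E(\tau-n)-C\rho_n^2-\beta_n.\end{aligned}$$
Comparing with (6.3), for large $n$,
$$\mathbb E(\tau-n)/n\le C\big(n^{1/4}g_n+n^{-0.48}+\sqrt n\,\beta_n\big).$$

Markov's inequality now bounds $\mathbb P(\tau\ge(1+h)n)$. The other ways of stopping without merging satisfy
$$\mathbb P(g_\tau\ge n^{-1/4})\le n^{1/4}g_n,\qquad\mathbb P(K_\tau\notin J')\le Cn^{-1/2},\qquad\mathbb P(\lambda^\tau\text{ not good})\le\beta_n.$$
By (6.2), the terms $n^{-0.48}$ and $n^{-1/2}$ are $O(n^{1/4}g_n)$. ∎

**Corollary 9.** *Realize the convergence in Proposition 7 almost surely. If $z_i=z_j$ and $\max(s_i,s_j)\le s<s'<0$, then*
$$\mathbb P\big(X_i(s)=X_j(s)\text{ and the discrete paths have not merged by time }n(s')\big)\to0.$$

*Proof.* Apply Proposition 8 at time $n(s)$, on the event $|X_i^c(s)-X_j^c(s)|\le\delta$. The upper limit is at most $C\delta$, for every $\delta>0$. ∎

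**Corollary 10.** *Fix $J$ and $h$ as in Proposition 8. Let $I\subset J$ be an interval, $n_1\ge(1+h)n$ and $n_2\ge(1+h)n_1$. Let $\mathcal S$ be the set of positions at time $n_1$ of the forward paths with $K_n\in I$.*

*Suppose some elements of $\mathcal S$ are assigned, $\mathcal F_{n_1}$-measurably, a removable partner box. Suppose that in each pair the two values of $K$ lie in $J$ and differ by at most $\delta n_1^{-1/4}$. Then the expected number of pairs that have not merged by time $n_2$ is at most*
$$C\delta(1+n^{1/4}|I|)+o(1),\qquad C=C(J,h).$$

*Proof.* Sum the bound of Proposition 8 over consecutive removable boxes of $\lambda^n$ with $K\in I$. Their gaps add up to at most $|I|$, so $\mathbb E|\mathcal S|\le1+Cn^{1/4}|I|+o(1)$. Now apply Proposition 8 at time $n_1$ to each pair. ∎

## 7. Proof of Theorem 1

Give $[-\infty,\infty]$ the metric $|\tanh a-\tanh a'|$. In this section, a forward path is a continuous map $[s,0]\to[-\infty,\infty]$, and a backward path is a continuous map $[-L,s]\to[-\infty,\infty]$. Paths defined at times before $-L$ are restricted. The distance between two paths is the difference of their starting times plus the uniform distance between their extensions by constants. Compact sets of paths carry the Hausdorff metric.

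The sets $\mathcal W^c$ and $\widehat{\mathcal W}^c$ are compact. Indeed, only finitely many steps occur before any time $s<0$. Near time $0$, paths are confined by the forward paths, whose directions are dense.

We recall the construction of the limit [FINR, SSS]. Let $\pi_d$, for $d\in\mathbb Q\times\mathbb Q_{<0}$, be coalescing standard Brownian motions started at the space-time points $d$. We call them the *skeleton*.

* **(W1)** The closure $\mathcal W$ of the skeleton is almost surely compact. It is the Brownian web.
* **(W2)** For rational $(a,s)$ with $s\le0$, the formula
$$\hat\pi_{(a,s)}(s')=\sup\{b\in\mathbb Q:\pi_{(b,s')}(s)<a\}=\inf\{b\in\mathbb Q:\pi_{(b,s')}(s)>a\},$$
for rational $s'<s$, almost surely defines a backward standard Brownian motion started at $(a,s)$. The closure $\widehat{\mathcal W}$ of these paths is compact. It is the dual web.

Let $\pi_d^c$ be the image under (1.1) of the forward path that Section 5 associates with $(z,d)$. By (4.2), it differs from the corresponding $X^c$ by a uniform $o(1)$ in probability.

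Use Proposition 7, Corollary 9 and Skorokhod's theorem. Every sequence $c\to\infty$ has a subsequence and a coupling in which, almost surely:

* **(a)** $\pi_d^c\to\pi_d$ for every $d$.
* **(b)** If $\pi_d(s)=\pi_{d'}(s)$ and $s<s'\le0$, then $\pi_d^c$ and $\pi_{d'}^c$ merge before time $s'$ for all large $c$.

It suffices to prove convergence in probability in this coupling.

**Step 1: equicontinuity.** Fix $\epsilon>0$ and $s\in[-L,0]$. By (W1), the positions at time $s$ of skeleton paths started before $s$ are dense. So finitely many of these paths cut space into pieces of diameter less than $\epsilon$, and move by less than $\epsilon$, throughout a neighbourhood of $s$.

No discrete path crosses their discrete approximations. Covering $[-L,0]$ by finitely many such neighbourhoods gives
$$\lim_{h\to0}\limsup_{c\to\infty}\operatorname{osc}^c(h)=0\quad\text{almost surely},\tag{7.1}$$
where $\operatorname{osc}^c$ is the common modulus of continuity of $\mathcal W^c\cup\widehat{\mathcal W}^c$.

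**Step 2: forward paths.** By (a) and (W1), it suffices to prove the following. For each $\epsilon>0$ there is a deterministic finite set of points $d$ such that, for large $c$ and with probability $1-O(\epsilon)$, every path of $\mathcal W^c$ is within $O(\epsilon)$ of one of the corresponding $\pi_d^c$.

Choose a rational $h<\epsilon$ such that $\mathbb P(\operatorname{osc}^c(3h)>\epsilon)<\epsilon$ for large $c$. Paths starting after time $-3h$ are then approximated by finitely many skeleton paths started at time $-h$. For any other path, let $s\in h\mathbb Z\cap[-L,-3h]$ be the first grid time at which it is defined.

If its position at time $s$ exceeds a large integer $R$, it stays weakly to the right of $\pi^c_{(R-1,s)}$. With high probability, both paths then stay within $\epsilon$ of $+\infty$. Positions below $-R$ are treated in the same way.

For positions in $[-R,R]$, apply Corollary 10 at the times $n(s)$, $n(s+h)$, $n(s+2h)$, with $|I|=O(c^{-1/4})$. By non-crossing, with high probability all these paths lie in a fixed bounded interval at time $s+h$. As partners take the nearest skeleton paths started at time $s+h$ from a finite grid of mesh $\delta$ covering that interval.

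The probability that some path fails to merge with its partner by time $s+2h$ is at most $C\delta+o(1)$. A path that does merge is within $O(\epsilon)$ of its partner. Taking $\delta$ small completes this step.

**Step 3: backward paths.** This step adapts the wedge argument of Sun and Swart [SS].

By (7.1), every sequence of discrete backward paths $\gamma^c$ has a subsequence converging to a path $\gamma$, with some starting time $s_\gamma$. Pass to a further subsequence such that each $\pi_d^c$ started before $s_\gamma$ eventually stays on one side of $\gamma^c$. Call $d$ *left* or *right* accordingly. Then $\pi_d\le\gamma$ for left $d$, and $\pi_d\ge\gamma$ for right $d$. Hence
$$\gamma(s')=\sup\{b\in\mathbb Q:(b,s')\text{ is left}\}\qquad\text{for rational }s'\in[-L,s_\gamma).\tag{7.2}$$

Comparing (7.2) with (W2) shows:
$$\text{if }\gamma\text{ starts at a rational point }(a,s),\text{ then }\gamma=\hat\pi_{(a,s)}.\tag{7.3}$$
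Between two distinct removable boxes there is an addable box. So starting points of discrete backward paths become dense, and every $\hat\pi_{(a,s)}$ is a limit of such paths.

It remains to show that every limit $\gamma$ lies in $\widehat{\mathcal W}$. This is clear if $s_\gamma=-L$. Otherwise fix a rational $s\in(-L,s_\gamma)$.

By (b), all $d$ with $\pi_d(s)=\gamma(s)$ are on the same side, because two forward paths separated by $\gamma^c$ cannot merge before $\gamma^c$ starts. By symmetry, assume that they are all right and that $\gamma(s)>-\infty$. Then a point $d$ earlier than $s$ is left exactly when $\pi_d(s)<\gamma(s)$. By (7.2),
$$\gamma(s')=\lim_{a\uparrow\gamma(s),\ a\in\mathbb Q}\hat\pi_{(a,s)}(s')\qquad\text{for rational }s'\in[-L,s).$$
Compactness gives $\gamma|_{[-L,s]}\in\widehat{\mathcal W}$. Letting $s\uparrow s_\gamma$ gives $\gamma\in\widehat{\mathcal W}$. ∎

## 8. Proof of Theorem 2

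Write $x_n=x_n(z)$. By (R4), its image under (1.1) is a backward path starting at $(0,0)$. By (7.1) and (7.3), this image converges to $s\mapsto\hat B(-s)$, where $\hat B$ is a standard Brownian motion.

Put $n=\lfloor ct^2\rfloor$, which corresponds in the limit to $s=-1/t$. Linearizing $F$ at $u_0$ gives
$$c^{-1/4}(x_n-u_0\sqrt n)\Longrightarrow\frac{\sqrt{v(z)}}{f(u_0)}\ t\hat B(1/t),\tag{8.1}$$
locally uniformly in $t>0$. The prefactor equals $\sigma$. By time inversion, $B_t=t\hat B(1/t)$ is a Brownian motion.

To include $t=0$, it suffices to show that
$$c^{-1/4}\max_{m\le c}|x_m-u_0\sqrt m|\quad\text{is tight},\tag{8.2}$$
since (8.2) can then be applied with $\delta c$ in place of $c$.

Let $a$ be small, with $a\ge4\rho_n$, and consider the forward paths from $y(z\pm a,n)$. By (4.3) and Doob's inequality, outside an event of probability $Cn^{-1/2}a^{-2}$, all diagrams from time $n$ on are good and both values of $K$ move by less than $a/2$. The directions of these two paths then lie on opposite sides of $z$, so the paths enclose $(x_m)$. Thus
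$$\mathbb P\Big(\sup_{m\ge n}|F(x_m/\sqrt m)-z|>3a\Big)\le Cn^{-1/2}a^{-2}.$$

Apply this to the powers of two $n\in[c^{1/4},c]$, with $a=Rn^{-1/4}(c/n)^{1/20}$. For fixed $R$, these values of $a$ tend to zero uniformly. The failure probabilities add up to $O(R^{-2})$. Outside the failure events,
$$|x_m-u_0\sqrt m|\le Ca\sqrt n\le CRc^{1/4}\qquad(n\le m\le2n).$$
For $m\le2c^{1/4}$, use $|x_m|\le m$. This proves (8.2).

The second Russian coordinate of the box $x_n$ is $\omega_{\lambda^n}(x_n)+2$. By Theorem 4, and because $x_n/\sqrt n\to u_0$, it almost surely equals
$$\sqrt n\,\Omega(u_0)+\big(\Omega'(u_0)+o(1)\big)(x_n-u_0\sqrt n)+O(n^{0.01}).$$
Together with (8.1) and (8.2), this proves (a). Part (b) is the case $t=1$, by (R4). ∎

## 9. Proof of Theorem 3

Let $\mathcal D_n$ be the set of directions of the trees that meet $\lambda^n$. By (R3), $\mathcal N_n=|\mathcal D_n|$. Every such tree contains a removable box of $\lambda^n$. Put
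$$\kappa(I)=\int_I\frac{da}{\sqrt{\pi v(a)}}.$$
The substitution $a=F(u)$ shows that $\kappa([0,1])$ is the constant in the theorem.

**Step 1: the bulk.** Let $I\subset(0,1)$ be a compact interval. We show that
$$n^{-1/4}|\mathcal D_n\cap I|\to\kappa(I)\quad\text{in }L^1.\tag{9.1}$$

Fix $\epsilon>0$. Apply (4.3) and Doob's inequality to finitely many paths, and use non-crossing. Outside an event of probability $O(n^{-1/2})$, no forward path started at time $n$ ever changes its value of $K$ by more than $\epsilon$. There are at most $\sqrt{2n}$ removable boxes, so the exceptional event contributes $O(1)$ to the expected counts.

It therefore suffices to prove (9.1) for the number $\mathcal N_n(I)$ of trees containing a removable box of $\lambda^n$ with $K\in I$. Define
$$Z_n(I,\delta)=\frac1\delta\int_I\mathbf 1\big\{\text{the paths from }y(a,n)\text{ and }y(a+\delta n^{-1/4},n)\text{ never merge}\big\}\,da .$$
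Use Proposition 7 and Corollary 9 with $c=n$ and starting time $-1$. By the reflection principle, the mean of the indicator tends to $\mathbb P(\sqrt{2v(a)}\,|B_1|<\delta)$. Indicators at distinct points $a$ are asymptotically independent. By dominated convergence,
$$Z_n(I,\delta)\to\kappa_\delta(I):=\frac1\delta\int_I\mathbb P\big(\sqrt{2v(a)}\,|B_1|<\delta\big)\,da\quad\text{in }L^2.$$
Moreover, $\kappa_\delta(I)\to\kappa(I)$ as $\delta\to0$.

Take compact intervals $I^-\subset I\subset I^+\subset(0,1)$, each contained in the interior of the next.

For the lower bound, note that the tree containing $y(a,n)$ is a step function of $a$. By non-crossing, it never returns to an earlier value. Each jump contributes at most $\delta n^{-1/4}$ to the integral. So for large $n$ and good $\lambda^n$,
$$\mathcal N_n(I)\ge n^{1/4}Z_n(I^-,\delta).$$

For the upper bound, put $n_1=\lceil(1+h)n\rceil$. Apply Corollary 10 with partners $y(a,n_1)$, where $a$ runs over a grid of mesh $\delta n_1^{-1/4}$ in $I^+$. The number of trees containing grid boxes is one plus the number of consecutive grid pairs that never merge. Averaging over translates of the grid gives
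$$\mathcal N_n(I)\le1+n_1^{1/4}Z_{n_1}(I^+,\delta)+E_n,$$
where $E_n\ge0$ and $\mathbb EE_n\le C\delta n^{1/4}+O(1)$, with $C$ independent of $\delta$.

Let $n\to\infty$, then $\delta\to0$, and finally $h\to0$ and $I^\pm\to I$. This proves (9.1).

**Step 2: the edges.** For rational $z\in(0,1)$, almost surely no tree has direction $z$. By (R4) and non-crossing, the removable boxes to the left of $x_n(z)$ are exactly those of direction less than $z$.

So for an open interval $I\subset(0,1)$, the function $x_n(\cdot)$ takes exactly $1+|\mathcal D_n\cap I|$ values on $I\cap\mathbb Q$. By (R4), this number has the same law as the number of boxes obtainable by inserting elements of $I$ into $P_n$. In particular, the two assertions of the theorem are equivalent.

Let $P_n^\theta$ be the subtableau of $P_n$ formed by the entries at most $\theta$. After division by $\theta$, it is the insertion tableau of a $\operatorname{Binomial}(n,\theta)$ number of independent uniform letters.

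If two numbers below $\theta$ create the same box in $P_n^\theta$, they also create the same box in $P_n$. Indeed, both bumping routes pass through that box, and the rest of a route depends only on the entry bumped there.

By (9.1), $\mathbb E|\mathcal D_k\cap(\frac14,\frac12)|\le Ck^{1/4}$ for all $k\ge0$. Jensen's inequality therefore gives
$$\mathbb E\,|\mathcal D_n\cap(\theta/4,\theta/2)|\le C(\theta n)^{1/4}.$$
Summing over dyadic scales gives $\mathbb E|\mathcal D_n\cap[0,\theta/2)|\le C(\theta n)^{1/4}$. Transposition preserves the law of $T$ and gives the same bound near $1$. Combining these bounds with (9.1) and letting $\theta\to0$ completes the proof. ∎
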